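\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\KL}[2]{\mathrm{KL}(#1\,\|\,#2)}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Bf}{\mathsf{B}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Optimal Distributed Sampling of Colorings\\ with $(1+\delta)\Delta$ Colors on General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study almost-uniform sampling of proper $q$-colorings of an $n$-vertex graph with maximum degree $\Delta$. Feng, Hayes and Yin showed that $O(\log n)$ rounds of communication suffice when $q\ge(2+\delta)\Delta$, and also when $q\ge 1.764\Delta$ if the degree is large and the girth is at least $9$. On general graphs, even a sequential polynomial-time sampler was known only for $q\ge(1+1/\e+\delta)\Delta$.

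We prove that for every $\delta>0$, on \emph{every} graph, if $q\ge(1+\delta)\Delta$ and $q\ge q_0(\delta)$, then:
\begin{itemize}
\item a distributed algorithm with short messages samples a coloring in $O(\log n)$ rounds;
\item the Glauber dynamics mixes in $O(n\log n)$ steps.
\end{itemize}
The hidden constants depend only on $\delta$. The main new tool is an inequality for random $3$-colorings. It also shows that for every $q>\Delta$, a Kempe component of a random $q$-coloring has expected size at most $q/(q-\Delta)$.
\end{abstract}

\section{Introduction}
Let $G=(V,E)$ be a graph with $n$ vertices and maximum degree $\Delta$. The \emph{Glauber dynamics} on proper $q$-colorings repeatedly picks a random vertex and gives it a random color that none of its neighbors has. It is conjectured to mix rapidly whenever $q\ge\Delta+2$. Jerrum~\cite{Jer} and Salas and Sokal~\cite{SS} proved rapid mixing for $q>2\Delta$.

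In the distributed version of the problem, each vertex is a processor that exchanges messages with its neighbors in synchronous rounds and finally outputs its own color. The cost is the number of rounds. Feng, Sun and Yin~\cite{FSY} proved a lower bound of $\Omega(\log n)$ rounds. The question is how few colors allow this bound to be attained.

\medskip\noindent\emph{Distributed chains:}
The Lazy Local Metropolis algorithm of Feng, Hayes and Yin~\cite{FHY} takes $O(\log n)$ rounds when $q\ge(2+\delta)\Delta$, a result obtained independently by Fischer and Ghaffari~\cite{FG}. For large $\Delta$ and girth at least $9$, the analysis in~\cite{FHY} reaches $q\ge(\alpha^*+\delta)\Delta$, where $\alpha^*\approx1.763$. Carlson, Frishberg and Vigoda~\cite{CFV} gave a distributed flip dynamics that mixes slightly below $11\Delta/6$, although its stationary distribution is not known to be uniform. Feng, Hayes and Yin~\cite{FHY2} later showed that the sequential Metropolis chain can be simulated with optimal parallel speedup.

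\medskip\noindent\emph{Sequential chains on general graphs:}
Coupling arguments lowered the ratio $q/\Delta$ to $11/6$~\cite{Vig}, then slightly below it~\cite{CDMPP}, and then to $1.809$~\cite{CV}. For large $\Delta$, Li and Oveis Gharan~\cite{LO} reached $1.7408$, and Yang~\cite{Yang} reached $1+1/\e+\delta\approx1.368$. The last two results bound the spectral gap. When $\Delta$ is unbounded, Yang's bound on the mixing time is $O(n^2\log q)$.

\medskip\noindent\emph{Graphs with special structure:}
For $q\ge(1+\delta)\Delta$ and large $\Delta$, Jain, Mizgerd and Vigoda~\cite{JMV}, building on~\cite{HV}, proved $O(n\log n)$ mixing of the Metropolis chain at girth $7$. Together with~\cite{FHY2}, this gives $O(\log n)$ rounds on those graphs. Chen and Liu~\cite{CL} proved a spectral gap in the same range at girth $5$. A constant number of extra colors suffices when the girth is large in terms of $\Delta$~\cite{CLMM}, and on line graphs~\cite{Haqi}.

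\subsection{Main results}
We reach the ratio $1+\delta$ with no assumption on the structure of the graph.

\begin{theorem}\label{thm:dist}
For every $\delta>0$ there is $q_0=q_0(\delta)$ such that the following holds. Let $G$ be any graph on $n$ vertices with maximum degree $\Delta$, and let $q\ge\max\{(1+\delta)\Delta,\,q_0\}$. For every $0<\epsilon<1/2$, the distributed Metropolis algorithm of Section~\ref{sec:alg} samples a uniform proper $q$-coloring of $G$, within total variation distance $\epsilon$, in $O(\log n+\log\frac1\epsilon)$ rounds. Messages have $O(\log\frac{nq}{\epsilon})$ bits. The hidden constants depend only on $\delta$.
\end{theorem}

\begin{theorem}\label{thm:glauber}
Under the same conditions, the Glauber dynamics has mixing rate $\tau(\epsilon)=O(n\log\frac n\epsilon)$, where the hidden constant depends only on $\delta$.
\end{theorem}

The number of rounds matches the lower bound of~\cite{FSY}. The ratio $1$ cannot be lowered: a proper coloring need not exist when $q\le\Delta$, and for even $4\le q<\Delta$ there is no efficient sampler unless $\mathsf{NP}=\mathsf{RP}$~\cite{GSV}. Theorem~\ref{thm:glauber} settles the Glauber dynamics conjecture asymptotically. It does not settle the case $q=\Delta+2$, and our $q_0(\delta)$ is very large. Also, the algorithm in Theorem~\ref{thm:dist} is a version of the one in~\cite{FHY2}; we make no claim about the Lazy Local Metropolis chain in this range.

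The key step does hold for all $q>\Delta$. An \emph{$\{a,b\}$-component}, or Kempe component, of a coloring is a connected component of the subgraph induced by the colors $a$ and $b$.

\begin{theorem}\label{thm:kempe}
Let $G$ be any graph with maximum degree $\Delta\ge1$, let $q>\Delta$, and let $v\in V$. In a uniform proper $q$-coloring conditioned on $v$ having color $1$, the $\{1,2\}$-component of $v$ has expected size at most $q/(q-\Delta)$.
\end{theorem}

This is the exact value on the infinite $\Delta$-regular tree.

Our proof builds on Yang's~\cite{Yang}. He observed that each color class is a hard-core model once a suitable background coloring is fixed. He then transferred the spectral gaps of these models to colorings by a Bochner-type argument (see also~\cite{BCDP,CL,Haqi,LO}). His constant $1+1/\e$ comes from the worst-case uniqueness threshold of the hard-core model.

We use instead the fact that an average color occupies a neighborhood fewer than once in expectation. The inequality behind Theorem~\ref{thm:kempe} turns this fact into a spectral gap for the hard-core models, on any graph. Applying it requires \emph{local uniformity}, meaning that the number of available colors at each vertex is concentrated. We derive local uniformity from a spectral gap, and break the circle by induction on the number of vertices. The same argument gives an entropy inequality with a constant independent of $\Delta$, which is what yields $O(\log n)$ rounds.

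\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:alg} describes the algorithm and reduces Theorems~\ref{thm:dist} and~\ref{thm:glauber} to an entropy inequality. Section~\ref{sec:kempe} treats Kempe components and the hard-core model. Section~\ref{sec:unif} derives local uniformity and the entropy inequality from a spectral gap. Section~\ref{sec:gap} proves the spectral gap.

\section{Preliminaries}\label{sec:prelim}

\subsection{Graph colorings}
Write $\Gamma(v)$ for the set of neighbors of $v$, and $\Gamma^+(v)=\Gamma(v)\cup\{v\}$. For $0<\beta<1$, a \emph{$\beta$-instance} is a graph with lists $L_v\subseteq[q]$ satisfying
\[
|L_v|\ge\deg(v)+\beta q\qquad\text{for all }v.
\]
We always assume $\beta q\ge3$. Let $\mu$ be the uniform distribution on the proper list colorings $\sigma$, and let $\mu_S$ and $\mu_v$ denote its marginals. A \emph{pinning} fixes the colors of some vertices, removes these vertices, and deletes their colors from their neighbors' lists. The result is again a $\beta$-instance.

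The set of \emph{available colors} at $v$ is $A_v(\sigma)=L_v\setminus\sigma(\Gamma(v))$. Its size $a_v=a_v(\sigma)$ lies in $[\beta q,q]$. We write $\sigma^{v\to c}$ for $\sigma$ with $v$ recolored $c$.

Given all other colors, a vertex has any particular color with probability at most $1/(\beta q)$. Treating the neighbors of $v$ one at a time, we see that each $c\in L_v$ is available at $v$ with probability at least $(1-\frac1{\beta q})^q\ge\e^{-2/\beta}$, even conditionally on $\sigma_v$. Hence, with $M=\e^{2/\beta}/\beta$,
\begin{equation}\label{eq:marg}
\mu_v(c)\le\frac1{\beta q}\le M\mu_v(c)\qquad(c\in L_v).
\end{equation}

\subsection{Mixing rate, variance and entropy}
The mixing rate $\tau(\epsilon)$ is the time after which a chain is within total variation distance $\epsilon$ of stationarity from every initial state. We write $\mu(f)$ for expectation, and $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(\mu)$.

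Let $P_v$ be conditional expectation given the colors of $V\setminus\{v\}$. Put $Q_v=\mathrm{Id}-P_v$ and $\En(f)=\sum_v\|Q_vf\|^2$. An instance has \emph{Poincar\'e constant $K$} if $\Var_\mu(f)\le K\En(f)$ for all $f$. Equivalently, $\sum_vQ_v$ has spectral gap at least $1/K$.

For a distribution $\nu$ on proper colorings and $S\subseteq V$, let
\[
h(S)=\E_{\sigma\sim\nu}\,\KL{\nu(\cdot\mid\sigma_{V\setminus S})}{\mu(\cdot\mid\sigma_{V\setminus S})}.
\]
An instance satisfies \emph{approximate tensorization} with constant $C$ if
\begin{equation}\label{eq:AT}
\KL\nu\mu\le C\sum_vh(\{v\})\qquad\text{for all }\nu.
\end{equation}
Equivalently, $\Ent_\mu(g)\le C\sum_v\mu(\Ent_vg)$ for all $g\ge0$, where $\Ent_v$ is entropy with respect to the update at $v$. We use the chain rule, the joint convexity of relative entropy, and the variational inequality
\begin{equation}\label{eq:DV}
\nu(\phi)\le\KL\nu\mu+\log\mu(\e^\phi).
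\end{equation}
The uniform distribution on $a$ points satisfies $\Ent(g^2)\le(2+\log a)\Var(g)$~\cite{DS}. So~\eqref{eq:AT} implies
\begin{equation}\label{eq:LSI}
\Ent_\mu(g^2)\le C(2+\log q)\,\En(g).
\end{equation}
We also use path coupling~\cite{BD}, and the fact that a coupling which contracts a metric at rate $\alpha$ gives spectral gap at least $\alpha$~\cite[Theorem 13.1]{LP}.

\section{The Distributed Metropolis Algorithm}\label{sec:alg}
In the continuous-time Metropolis chain $(X_t)_{t\ge0}$ on $[q]^V$, each vertex has a Poisson clock of rate $1$. A ring of $v$ at time $t$ produces an \emph{update} $(v,t,c)$ with $c$ uniform in $[q]$. The vertex takes the color $c$ if no neighbor has it. The following simulation, and the idea of its analysis, are due to~\cite{FHY2}. It has parameters $T$ and $\ell$.

\begin{enumerate}
\item Each vertex picks an arbitrary initial color and draws its updates in $[0,T]$.
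\item During $\ell+1$ rounds, it sends its initial color and its updates to its neighbors, one per round.
\item In each of the next $\ell$ rounds, $v$ examines its earliest unresolved update $(v,t,c)$. A neighbor $u$ is \emph{settled} in either of two cases:
\begin{itemize}
\item the outcomes of all updates of $u$ before time $t$ have been announced;
\item $c$ is neither the color of $u$ after its announced updates, nor the color proposed by an unannounced update of $u$ before time $t$.
\end{itemize}
In both cases $v$ knows whether $X_t(u)=c$. If all neighbors are settled, $v$ resolves the update and announces the outcome.
\item Each vertex outputs its current color.
\end{enumerate}

\begin{lemma}\label{lem:sim}
If $q\ge\Delta$, then for some $\ell=O(T+\log\frac n\epsilon)$ the output is $X_T$ with probability at least $1-\epsilon/4$.
\end{lemma}
\begin{proof}
Say that $(v,t,c)$ \emph{depends on} an earlier update $(u,t',c')$ if $u=v$, or if $u\in\Gamma(v)$ and $c\in\{c',X_{t'-}(u)\}$. Once all updates on which $(v,t,c)$ depends are announced, it is the earliest unresolved update of $v$ and all neighbors are settled. So the algorithm succeeds unless there is a chain of $\ell$ updates, each depending on the previous one. Given the process up to an update, the updates that depend on it arrive at rate at most $1+2\Delta/q\le3$. The expected number of such chains is therefore at most $n(3T)^\ell/\ell!$.
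\end{proof}

The rest of the paper proves the following theorem, which implies our mixing results.

\begin{theorem}\label{thm:AT}
For every $0<\beta<1$ there are $q_0$ and $C$ such that every $\beta$-instance with $q\ge q_0$ satisfies approximate tensorization with constant $C$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:dist} and~\ref{thm:glauber}]
With all lists equal to $[q]$ we have a $\beta$-instance for $\beta=\delta/(1+\delta)$. If $q\ge4\Delta$, the standard path coupling shows that the Glauber dynamics mixes in $O(n\log\frac n\epsilon)$ steps and the Metropolis chain in time $O(\log\frac n\epsilon)$. So assume $q<4\Delta<4n$. Then $\KL\nu\mu\le n\log(4n)$ for every distribution $\nu$ on proper colorings.

Updating $v$ lowers $\KL\nu\mu$ by exactly $h(\{v\})$. By convexity and~\eqref{eq:AT}, a Glauber step multiplies $\KL\nu\mu$ by at most $1-\frac1{Cn}$. Pinsker's inequality gives Theorem~\ref{thm:glauber}.

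In the Metropolis chain each vertex accepts proposals at rate at least $\beta$, and has no conflict after its first acceptance. So the coloring is proper by time $\beta^{-1}\log(4n/\epsilon)$, except with probability $\epsilon/4$. On proper colorings the generator is $-\sum_v\frac{a_v}qQ_v$. Since $\Cov(g,\log g)\ge\Ent(g)$, the density $g_t$ of the chain satisfies
\[
\tfrac{d}{dt}\Ent_\mu(g_t)\le-\beta\sum_v\mu(\Ent_vg_t)\le-\tfrac\beta C\Ent_\mu(g_t).
\]
Thus $X_T$ is within distance $\epsilon/2$ of $\mu$ for some $T=O(\log\frac n\epsilon)$, and Lemma~\ref{lem:sim} applies. Finally, $O(\log\frac n\epsilon)$ bits of each update time determine the order of all updates, except with probability $\epsilon/4$.
\end{proof}

\section{Kempe Components and the Hard-Core Model}\label{sec:kempe}
For activities $\lambda\in[0,\infty)^V$, the \emph{hard-core model} $\pi_\lambda$ gives an independent set $I$ probability proportional to $\prod_{v\in I}\lambda_v$. Write $\nabla_vg(I)=g(I)-g(I\setminus\{v\})$. In this section we show that one reference model with small marginals gives a spectral gap for all smaller activities.

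\begin{theorem}\label{thm:HC}
Let $0<\beta<1$, and let $\lambda^*\in(0,\infty)^V$ satisfy $\sum_{u\in\Gamma(v)}\lambda^*_u\le2/\beta$ for all $v$. Suppose there is a random activity vector $\kappa$ such that, for every vertex $w$,
\begin{equation}\label{eq:ref}
\E\Big[\min\{1,\kappa_w/\lambda^*_w\}-\pi_\kappa\big(|I\cap\Gamma^+(w)|\big)\Big]\ge\beta/2.
\end{equation}
Then for all $0\le\lambda\le\lambda^*$ and all $g$,
\[
\Var_{\pi_\lambda}(g)\le K_1\,\pi_\lambda\Big(\sum_{v\in I}(\nabla_vg)^2\Big),\qquad K_1=2(4/\beta)^{2/\beta}.
\]
\end{theorem}

\subsection{An inequality for three colors}
The next lemma says that a $\{1,2\}$-component has, on average, about as many edges to color $3$ as it has vertices, or more. There is no assumption on degrees.

\begin{lemma}\label{lem:three}
Let each vertex of a finite graph have one of the lists $\{1,2,3\}$, $\{1,2\}$, $\{3\}$, and call the vertices of the first kind \emph{flexible}. Fix a vertex $r$, and let $\sigma$ be uniform among the proper list colorings with $\sigma_r=1$, assuming there is one. Let $\Kc$ be the $\{1,2\}$-component of $r$. Let $N$ be the number of flexible vertices in $\Kc$, and let $Y$ be the number of edges from $\Kc$ to vertices of color $3$. Then
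\[
\E N\le1+\E Y.
\]
\end{lemma}
\begin{proof}
We explore $\Kc$, starting with only $r$ revealed. While some unrevealed vertex $w$ has a revealed neighbor $p$ of color $1$ or $2$, take the first such pair $(w,p)$ in a fixed order and reveal $\sigma_w$. This step has \emph{type} $c$, where $\{c,\sigma_p\}=\{1,2\}$. Thus $\sigma_w\in\{c,3\}$. At the end we have revealed $\Kc$ and its outer boundary $\partial\Kc$, which has color $3$.

Call the step \emph{free} if the $\{c,3\}$-component of $w$ consists of flexible vertices, none of which was revealed earlier. Let $J$ count the free steps with $\sigma_w\ne3$, and $J'$ those with $\sigma_w=3$. At a free step, exchanging $c$ and $3$ on the component of $w$ preserves the earlier exploration, keeps the step free, and switches its outcome. Hence
\begin{equation}\label{eq:JJ}
\E J=\E J'.
\end{equation}

For $c\in\{1,2\}$, a \emph{$c$-piece} is a component of the subgraph induced by $\sigma^{-1}(\{c,3\})\setminus\Kc$ that meets $\partial\Kc$. A piece is \emph{clean} if all its vertices are flexible. Let $R_c$ be the number of clean $c$-pieces. We claim that for every $\sigma$,
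\begin{equation}\label{eq:count}
Y\ge N+R_1+R_2-J-J'-1.
\end{equation}
Consider a $\{c,3\}$-component $D$ that contains a revealed vertex. It is the disjoint union of the independent set $D\cap\Kc$ and some $c$-pieces. Contracting these pieces leaves a connected graph. So the number $Y_D$ of edges from $D\cap\Kc$ to color $3$ satisfies
\[
Y_D\ge|D\cap\Kc|+\#\{c\text{-pieces in }D\}-1.
\]
If $D$ has a vertex that is not flexible, it lies in $\Kc$ or in a piece that is not clean. In that case
\[
Y_D\ge\#\{\text{flexible vertices of }D\cap\Kc\}+\#\{\text{clean }c\text{-pieces in }D\}.
\]
Otherwise this bound holds with an extra term $-1$, which we charge to the first revealed vertex $w$ of $D$. If $w\neq r$, the neighbor $p$ used to reveal $w$ is not in $D$, so it does not have color $c$. Thus $w$ was revealed in a free step of type $c$. Each free step is charged at most once, and so is $r$. Summing over $c$ and $D$ proves~\eqref{eq:count}.

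Next we show that
\begin{equation}\label{eq:JR}
\E J'\le\E R_1=\E R_2.
\end{equation}
Let $Z_c(w)$ indicate that $w\in\partial\Kc$, that the $c$-piece of $w$ is clean, and that $w$ is the first revealed vertex of this piece. Then $R_c=\sum_wZ_c(w)$. Writing $c(w)$ for the type of the step that reveals $w$, we also have $J'\le\sum_{w\in\partial\Kc}Z_{c(w)}(w)$. Now exchange the colors $1$ and $2$ everywhere \emph{outside} $\Kc$. This is an involution on our colorings. It leaves the whole exploration unchanged, including the types, and it interchanges $Z_1$ and $Z_2$. So $Z_1(w)$ and $Z_2(w)$ have the same conditional expectation given the exploration, and~\eqref{eq:JR} follows.

By~\eqref{eq:JJ} and~\eqref{eq:JR}, $\E[R_1+R_2-J-J']\ge0$. Take expectations in~\eqref{eq:count}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kempe}]
Let $\Kc$ be the component. For each color $b\ge3$, condition on the color classes other than $1,2,b$ and apply Lemma~\ref{lem:three} to the remaining graph. Then sum over $b$. Since $\Kc$ is connected, at most $\Delta|\Kc|-2(|\Kc|-1)$ edges leave it. Hence $(q-2)(\E|\Kc|-1)\le(\Delta-2)\E|\Kc|+2$, which is the claim.
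\end{proof}

\subsection{Proof of the hard-core bound (Theorem~\ref{thm:HC})}
\emph{Step 1: three independent sets.}
Fix $\lambda\le\lambda^*$, a vertex $v$ with $\lambda_v>0$, and a value of $\kappa$. Take independent $I_1,I_2\sim\pi_\lambda$ and $I_3\sim\pi_\kappa$, and condition on $v\in I_1$. A \emph{particle} is a pair $(w,i)$ with $w\in I_i$; it has \emph{site} $w$ and color $i$. Join two particles if their sites are equal or adjacent. This gives a properly $3$-colored graph, with root $r=(v,1)$.

Let $m_w=\min\{\lambda_w,\kappa_w\}$. Independently, give $(w,i)$ the list $\{1,2,3\}$ with probability $m_w/\lambda_w$ if $i\le2$, and with probability $m_w/\kappa_w$ if $i=3$. Otherwise give it the list $\{1,2\}$ or $\{3\}$, respectively. The probability of an outcome is proportional to a product over particles, with factors $m_w$, $\lambda_w-m_w$ and $\kappa_w-m_w$ for the three lists. These factors do not depend on the colors.

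Condition on the list of the root and on the multiset of (site, list) pairs of the other particles, labeling identical particles in random order. The coloring is then uniform among the proper list colorings in which $r$ has color $1$. So Lemma~\ref{lem:three} applies. The component $\Kc$ is a function of $(I_1,I_2)$, and therefore
\[
\E\sum_{(w,i)\in\Kc}\Big[\min\{1,\kappa_w/\lambda_w\}-\pi_\kappa\big(|I\cap\Gamma^+(w)|\big)\Big]\le1.
\]
The law of $\Kc$ does not involve $\kappa$. Averaging over $\kappa$ and using~\eqref{eq:ref} gives $\E|\Kc|\le k$, where $k=2/\beta$.

\medskip\noindent\emph{Step 2: covariances.}
Exchanging the colors $1$ and $2$ outside $\Kc$ preserves the law of $(I_1,I_2)$; this is the usual two-replica argument~\cite{vdB}. Hence
\[
\pi_\lambda(u\in I\mid v\in I)-\pi_\lambda(u\in I)=\Pr[(u,1)\in\Kc]-\Pr[(u,2)\in\Kc].
\]
Let $\mathbf 1_v$ indicate $v\in I$, and put $p_v=\pi_\lambda(v\in I)$. We get $\sum_u|\Cov(\mathbf 1_u,\mathbf 1_v)|\le kp_v$, and so $\Var(\sum_vx_v\mathbf 1_v)\le k\sum_vp_vx_v^2$ for all $x$. Taking $x_v=\Cov(g,\mathbf 1_v)/p_v$ and applying Cauchy--Schwarz yields
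\begin{equation}\label{eq:SI}
\sum_{v:\,p_v>0}\Cov_{\pi_\lambda}(g,\mathbf 1_v)^2/p_v\le k\Var_{\pi_\lambda}(g)\qquad\text{for all }\lambda\le\lambda^*.
\end{equation}

\medskip\noindent\emph{Step 3: the spectral gap.}
This is the field dynamics argument of~\cite{CFYZ,CE}. Give each vertex an independent uniform time in $[0,1]$, and let $I_t$ consist of the vertices of $I$ with time at most $t$. Given $I_t$, the set $I\setminus I_t$ is hard-core with activities at most $(1-t)\lambda$. Write $p_v(t)$, $\Var_t$ and $\Cov_t$ for its marginals, variances and covariances. A vertex $v$ joins $I_t$ at rate $p_v(t)/(1-t)$, and the martingale $\E[g\mid I_t]$ then jumps by $\Cov_t(g,\mathbf 1_v)/p_v(t)$. By~\eqref{eq:SI},
\[
-\frac d{dt}\E\,\Var_t(g)=\frac1{1-t}\E\sum_v\frac{\Cov_t(g,\mathbf 1_v)^2}{p_v(t)}\le\frac k{1-t}\E\,\Var_t(g).
\]
So $\Var(g)\le(1-t)^{-k}\,\E\,\Var_t(g)$. Take $1-t=\beta/4$. The activities in each neighborhood now sum to at most $1/2$. Consider the chain that deletes each occupied vertex at rate $1$ and adds each addable vertex at a rate equal to its activity. Under the identity coupling, a disagreement disappears at rate at least $1$ and spreads at rate at most $1/2$. The spectral gap is thus at least $1/2$, which gives $\E\,\Var_t(g)\le2\,\E\sum_{v\in I}(\nabla_vg)^2$. \qed

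\section{Local Uniformity and Entropy from a Spectral Gap}\label{sec:unif}

\begin{theorem}\label{thm:boost}
For all $0<\beta<1$ and $K\ge1$ there are $q_1$ and $C$ such that the following holds for $q\ge q_1$. Suppose a $\beta$-instance and all its pinnings have Poincar\'e constant $K$. Then:
\begin{enumerate}
\item[(a)] $\mu\big(|a_v-\mu(a_v)|\ge\zeta q\big)\le2\exp(-\zeta^2q/C)$ for all $v$ and all $0<\zeta\le1$;
\item[(b)] the instance satisfies approximate tensorization with constant $C$.
\end{enumerate}
\end{theorem}

We assume the hypothesis throughout this section, and note that pinnings inherit it. All constants depend only on $\beta$ and $K$. The general route from a spectral gap to entropy, through spectral and entropic independence, is that of~\cite{Univ,CLV,EI,CE}. We give a direct proof because the constant must not depend on $q$ or $\Delta$.

\subsection{Concentration}
\begin{lemma}\label{lem:conc}
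Let $b_u:[q]\to[0,1]$ for $u\in V$. Suppose that $|\phi(\sigma)-\phi(\sigma')|\le b_u(\sigma_u)+b_u(\sigma'_u)$ whenever $\sigma$ and $\sigma'$ differ only at $u$. Then, with $C_1=\e^2MK^2/\beta$,
\[
\log\mu\big(\e^{\phi-\mu(\phi)}\big)\le C_1B,\qquad\text{where }B=\frac1q\sum_{u,c}b_u(c)^2.
\]
\end{lemma}
\begin{proof}
Let $\nu\propto\e^\phi\mu$ and $H=\KL\nu\mu$. The left side equals $\nu(\phi)-\mu(\phi)-H$. Reveal the colors of $\sigma\sim\nu$ in a uniformly random order of the vertices. At the stage when the set $S$ of unrevealed vertices has size $k$, let $\mu'$ and $\nu'$ be the conditional laws. Put $y_u(c)=\mu'(\phi\mid\sigma_u=c)-\mu'(\phi)$. By telescoping and by the chain rule,
\[
\nu(\phi)-\mu(\phi)=\sum_{k=1}^n\frac1k\E\sum_{u\in S}\sum_c\big(\nu'_u(c)-\mu'_u(c)\big)y_u(c),\qquad
H=\sum_{k=1}^n\frac1k\E\sum_{u\in S}\KL{\nu'_u}{\mu'_u}.
\]
By~\eqref{eq:marg}, $\nu'_u(c)\le\e^2/(\beta q)\le\e^2M\mu'_u(c)$. Consequently
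\[
\sum_c\frac{(\nu'_u(c)-\mu'_u(c))^2}{\mu'_u(c)}\le2\e^2M\,\KL{\nu'_u}{\mu'_u}.
\]

Let $\Theta=\sum_{u\in S}\sum_c\mu'_u(c)y_u(c)^2$ and $y=\sum_{u\in S}y_u(\sigma_u)$. Then $\Cov_{\mu'}(y,\phi)=\Theta$, and the Poincar\'e inequality gives $\Var_{\mu'}(y)\le K\Theta$. So $\Theta\le K\Var_{\mu'}(\phi)$. A second use of the Poincar\'e inequality gives
\[
\Theta\le K^2\,\frac2{\beta q}\sum_{u\in S}\sum_cb_u(c)^2.
\]
As $S$ is a uniform $k$-subset, $\E\Theta\le\frac kn\cdot2K^2B/\beta$. By Cauchy--Schwarz, $\nu(\phi)-\mu(\phi)\le2\sqrt{C_1BH}\le C_1B+H$.
\end{proof}

Recoloring a neighbor of $v$ changes $a_v$ by at most $1$. So Lemma~\ref{lem:conc} applies to $\phi=\pm ta_v$ with $B\le t^2q$, for $0<t\le1$. Markov's inequality with $t=\zeta/(2C_1)$ proves part~(a) of Theorem~\ref{thm:boost}.

\subsection{Two bounds on the entropy of marginals}
\begin{lemma}\label{lem:subadd}
There is $C_2$ such that $\sum_v\KL{\nu_v}{\mu_v}\le C_2\KL\nu\mu$ for all $\nu$.
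\end{lemma}
\begin{proof}
Write $H=\KL\nu\mu$. For $c\in L_v$ put $r=r_v(c)=\nu_v(c)/\mu_v(c)$ and $d=d_v(c)=\min\{r-1,1\}$. Let
\[
\Sigma=\sum_{v,c}\mu_v(c)(r-1)d\ \ge\ \sum_{v,c}\mu_v(c)d^2.
\]
Apply~\eqref{eq:DV} and Lemma~\ref{lem:conc} to $\phi=t\sum_vd_v(\sigma_v)$. By~\eqref{eq:marg} we have $B\le Mt^2\Sigma$, so $t\Sigma\le H+C_1Mt^2\Sigma$. Taking $t=1/(2C_1M)$ gives $\Sigma\le4C_1MH$.

The sum to be bounded is $\sum_{v,c}\mu_v(c)(r\log r-r+1)$. The terms with $r\le2$ contribute at most $\Sigma$, because $r\log r-r+1\le(r-1)^2$. The other terms contribute at most $\nu(\phi')$, where $\phi'=\sum_v\mathbf 1\{r_v(\sigma_v)>2\}\log r_v(\sigma_v)$. Revealing one vertex at a time and using~\eqref{eq:marg},
\[
\mu(\e^{\phi'})\le\prod_v\Big(1+M\sum_{c:\,r>2}\mu_v(c)(r-1)\Big)\le\e^{M\Sigma}.
\]
Thus $\nu(\phi')\le H+M\Sigma$ by~\eqref{eq:DV}.
\end{proof}

\begin{lemma}\label{lem:local}
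There is $C_3\ge1$ such that for all $\nu$ and $v$,
\[
\KL{\nu_v}{\mu_v}\le C_3\,h(\{v\})+\frac{C_3}q\KL{\nu_{\Gamma^+(v)}}{\mu_{\Gamma^+(v)}}.
\]
\end{lemma}
\begin{proof}
Let $m$ be the law of a uniform color in $A_v(\sigma)$, where $\sigma\sim\nu$. By convexity, $\KL{\nu_v}m\le h(\{v\})$. Put $d(c)=m(c)/\mu_v(c)-1$ on $L_v$, and $d=0$ elsewhere. Then $|d|\le M$ by~\eqref{eq:marg}. Let $\chi=\mu_v(d^2)=m(d)$. Using $\log(1+d)\le d$ and then~\eqref{eq:DV},
\[
\KL{\nu_v}{\mu_v}\le\KL{\nu_v}m+\nu_v(d)\le2\KL{\nu_v}m+\log m(\e^d)\le2h(\{v\})+(1+M\e^M)\chi.
\]

It remains to bound $\chi$. Let $\phi_0(\sigma)$ be the average of $d$ over $A_v(\sigma)$. It depends only on $\sigma_{\Gamma(v)}$, and it satisfies $\nu(\phi_0)=\chi$ and $\mu(\phi_0)=0$. Let $\bar d=\frac1{\beta q}\sum_c|d(c)|$, so that $|\phi_0|\le\bar d\le M/\beta$. Recoloring a neighbor of $v$ from $c$ to $c'$ changes $\phi_0$ by at most $(|d(c)|+|d(c')|+2\bar d)/(\beta q)$.

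For a small constant $t$, Lemma~\ref{lem:conc} therefore applies to $\phi=tq\phi_0$, with $b_u(c)=\frac t\beta(|d(c)|+\bar d)$ for $u\in\Gamma(v)$ and $b_u=0$ otherwise. Here $B=O(t^2)\sum_cd(c)^2=O(t^2q\chi)$. Applying~\eqref{eq:DV} to the marginals on $\Gamma^+(v)$,
\[
tq\chi\le\KL{\nu_{\Gamma^+(v)}}{\mu_{\Gamma^+(v)}}+O(t^2q\chi).
\]
For $t$ small enough, the last term is absorbed into the left side.
\end{proof}

\subsection{Proof of approximate tensorization (Theorem~\ref{thm:boost}(b))}
Fix $\nu$. For $v\in S$ let $s_v(S)=h(S)-h(S\setminus\{v\})$. By the chain rule, this is the expected relative entropy of the marginals at $v$ given $\sigma_{V\setminus S}$. Apply Lemmas~\ref{lem:subadd} and~\ref{lem:local} to the instance pinned outside $S$, and average over the pinning:
\begin{align}
\sum_{v\in S}s_v(S)&\le C_2\,h(S),\label{eq:s1}\\
s_v(S)&\le C_3\,h(\{v\})+\frac{C_3}q\big(h(S)-h(S\setminus\Gamma^+(v))\big).\label{eq:s2}
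\end{align}
Let $S_\theta$ contain each vertex independently with probability $\theta$, and put $\varphi(\theta)=\E\,h(S_\theta)$. By~\eqref{eq:s1},
\[
\theta\varphi'(\theta)=\E\sum_{v\in S_\theta}s_v(S_\theta)\le C_2\varphi(\theta).
\]
Hence $\KL\nu\mu=\varphi(1)\le\theta^{-C_2}\varphi(\theta)$. Fix $\theta=1/(4C_3)$. It suffices to show that $\varphi(\theta)\le\sum_vh(\{v\})$.

Order the vertices. For $u\in\Gamma(v)$, let $\Lambda_{vu}$ consist of $v$ and the neighbors of $v$ that precede $u$. Expand the difference in~\eqref{eq:s2} by removing $v$ first and then its neighbors in order. The first term is $s_v(S)$, which can be absorbed when $q\ge2C_3$. This gives
\[
s_v(S)\le2C_3\,h(\{v\})+\frac{2C_3}q\sum_{u\in\Gamma(v)\cap S}s_u(S\setminus\Lambda_{vu}).
\]
Define
\[
\bar s_v=\max_{W\subseteq V\setminus\{v\}}\E\,s_v\big((S_\theta\cap W)\cup\{v\}\big),
\]
and take $S=(S_\theta\cap W)\cup\{v\}$ above. A neighbor $u$ lies in $S$ with probability at most $\theta$. Given that it does, $S\setminus\Lambda_{vu}$ has the law of $(S_\theta\cap W')\cup\{u\}$ for a deterministic set $W'$. Therefore
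\[
\bar s_v\le2C_3\,h(\{v\})+\frac1{2q}\sum_{u\in\Gamma(v)}\bar s_u.
\]
Degrees are at most $q$, so summing over $v$ gives $\sum_v\bar s_v\le4C_3\sum_vh(\{v\})$. Finally, removing the vertices of $S_\theta$ in order shows that $\varphi(\theta)\le\theta\sum_v\bar s_v\le\sum_vh(\{v\})$. \qed

\section{Spectral Gap with Local Uniformity}\label{sec:gap}
We now show that any Poincar\'e constant improves to a fixed one when $q$ is large. Recall $K_1=K_1(\beta)$ from Theorem~\ref{thm:HC}.

\begin{theorem}\label{thm:improve}
For all $0<\beta<1$ and $K\ge1$ there is $q_2$ such that the following holds for $q\ge q_2$. If a $\beta$-instance and all its pinnings have Poincar\'e constant $K$, then the instance has Poincar\'e constant $2K_1$.
\end{theorem}

We first deduce Theorem~\ref{thm:AT}.

\begin{proof}[Proof of Theorem~\ref{thm:AT}]
Let $K=4MK_1$, and let $q$ be large enough for Theorems~\ref{thm:boost} and~\ref{thm:improve} with this $K$. We show by induction on the number of vertices that every $\beta$-instance has Poincar\'e constant $2K_1$. Theorem~\ref{thm:boost}(b) then completes the proof. The empty instance is trivial.

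Fix a vertex $v$, and let $P'$ be conditional expectation given $\sigma_v$. On functions of $\sigma_v$, the operator $P'P_vP'$ is a Markov chain on $L_v$. By Section~\ref{sec:prelim}, each of its transition probabilities is at least $\e^{-2/\beta}/q\ge1/(M|L_v|)$. So on mean-zero functions $\|P_vP'\|^2=\|P'P_vP'\|\le1-1/M$. Since $P_v$ and $P'$ are orthogonal projections, on the same space
\[
\|P_v+P'\|\le1+\|P_vP'\|\le2-\frac1{2M}.
\]
Applying the induction hypothesis to the pinnings of $v$, we get
\[
\Var_\mu(f)\le2M\big(\|Q_vf\|^2+\|f-P'f\|^2\big)\le K\En(f).
\]
All other pinnings have Poincar\'e constant $2K_1\le K$ by induction. So Theorem~\ref{thm:improve} applies.
\end{proof}

The rest of the section proves Theorem~\ref{thm:improve}. Its hypothesis makes Theorem~\ref{thm:boost} available. The terms $O(\cdot)$ and $o(1)$ refer to $q\to\infty$, and are uniform over instances for fixed $\beta$ and $K$. Put
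\[
a_v^*=\mu(a_v)-\beta^2q/4,\qquad\lambda^*_v=\frac1{a_v^*-1},\qquad\omega_v(\sigma)=\mathbf 1\{a_v(\sigma)\ge a_v^*\}.
\]
By local uniformity, $\mu(\omega_v=0)\le\e^{-\Omega(q)}$.

\subsection{The hidden hard-core models}
The following construction is Yang's~\cite{Yang}. Fix a color $c$, draw $\sigma\sim\mu$, and let $I=\sigma^{-1}(c)$. Recolor each $v\in I$ independently with a uniform color from $A_v(\sigma)\setminus\{c\}$. The result is a proper coloring $\eta$ that does not use $c$. We recover $\sigma$ from $(\eta,I)$ by giving color $c$ to $I$.

Whenever $c\in A_v(\sigma)$ we have $A_v(\sigma)=A_v(\eta)$. So the probability of $(\eta,I)$ is proportional to $\prod_{v\in I}1/(a_v(\eta)-1)$. Thus, given $\eta$, the set $I$ has law $\pi_\kappa$, where
\[
\kappa_v=\frac{\mathbf 1\{c\in L_v\}}{a_v(\eta)-1}.
\]

\begin{lemma}\label{lem:hidden}
For large $q$, the activities $\lambda^*$ satisfy the hypotheses of Theorem~\ref{thm:HC}.
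\end{lemma}
\begin{proof}
We have $0<\lambda_v^*\le2/(\beta q)$, which gives the first hypothesis. For~\eqref{eq:ref}, take $\kappa$ as above with $c$ uniform in $[q]$. Each vertex has exactly one color, so
\[
\E\,\pi_\kappa\big(|I\cap\Gamma^+(w)|\big)=\frac{\deg(w)+1}q.
\]
If $c\in L_w$, then $A_w(\eta)\setminus\{c\}\subseteq A_w(\sigma)$, and so $\kappa_w\ge1/a_w(\sigma)$. In that case
\[
\min\{1,\kappa_w/\lambda_w^*\}\ge1-\frac{(a_w(\sigma)-a_w^*+1)_+}{\beta q}.
\]
By local uniformity, the right side has mean at least $1-\beta/4-o(1)$. The left side of~\eqref{eq:ref} is therefore at least $(|L_w|-\deg(w))/q-\beta/4-o(1)\ge\beta/2$.
\end{proof}

\subsection{Comparison with single colors}
Let $\gamma>0$ be the spectral gap of $\sum_vQ_v$. We may assume $\gamma\le1$. Let $f$ be a corresponding eigenfunction, and put $g_v=Q_vf$. Normalize $f$ so that
\[
\sum_v\|g_v\|^2=1,\qquad\text{and hence}\qquad\Big\|\sum_vg_v\Big\|^2=\gamma.
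\]
We use the rank-one projections of~\cite{LO}. For fixed colors on $V\setminus\{v\}$, let $Q_{v,c}$ be the orthogonal projection onto the function $\mathbf 1\{\sigma_v=c\}-1/a_v$ if $c\in A_v$, and let $Q_{v,c}=0$ otherwise. For $x\in\ker P_v$ and $c\in A_v$,
\begin{equation}\label{eq:proj}
Q_{v,c}x(\sigma)=\begin{cases}x(\sigma)&\text{if }\sigma_v=c,\\[2pt]-x(\sigma^{v\to c})/(a_v-1)&\text{if }\sigma_v\ne c.\end{cases}
\end{equation}
It follows that $\sum_cQ_{v,c}=\frac{a_v}{a_v-1}Q_v$. Define
\[
\Phi_c=\sum_v\omega_vQ_{v,c}f.
\]
Theorem~\ref{thm:improve} follows from the next two lemmas, which give $\gamma\ge1/K_1-o(1)$. They adapt the local and global comparisons of~\cite{Yang} so that vertices with few available colors are discarded.

\begin{lemma}\label{lem:upper}
$\sum_c\|\Phi_c\|^2\le\gamma+o(1)$.
\end{lemma}
\begin{lemma}\label{lem:lower}
$\sum_c\|\Phi_c\|^2\ge1/K_1-o(1)$.
\end{lemma}

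For $u\ne v$, let $z_{uv}$ be the orthogonal projection of $f$ onto $\ker P_u\cap\ker P_v$. Put $Z=\sum_{u\ne v}\|z_{uv}\|^2$; all sums over pairs are over ordered pairs. If $u$ and $v$ are not adjacent, then $\sigma_u$ and $\sigma_v$ are independent given the other colors. In that case $z_{uv}=Q_ug_v$ and $\langle g_u,g_v\rangle=\|z_{uv}\|^2$. For adjacent vertices we need the following estimates.

\begin{lemma}\label{lem:edge}
Let $uv\in E$. For $x\in\ker P_u$ and $y\in\ker P_v$, put $\Bf_{uv}(x,y)=\sum_c\langle Q_{u,c}x,Q_{v,c}y\rangle$. Then:
\begin{enumerate}
\item[(i)] $|\Bf_{uv}(x,y)|=O(1/q)\|x\|\|y\|$;
\item[(ii)] $\langle g_u,g_v\rangle=\|z_{uv}\|^2+\Bf_{uv}(g_u,g_v)+O(q^{-2})\|g_u\|\|g_v\|$;
\item[(iii)] $\|Q_ug_v\|^2\le\|z_{uv}\|^2+O(q^{-2})\|g_v\|^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Cauchy--Schwarz it suffices to prove the estimates given the colors outside $\{u,v\}$. Then $(\sigma_u,\sigma_v)$ is uniform on the pairs $(i,j)\in A\times A'$ with $i\ne j$, where $\beta q\le|A|,|A'|\le q$. By homogeneity we may use the counting measure on these pairs. Extend all functions by zero to the other pairs. Since $x(c,c)=y(c,c)=0$, formula~\eqref{eq:proj} gives
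\[
\Bf_{uv}(x,y)=\sum_c\sum_{i\ne j}\frac{x(c,j)\,y(i,c)}{(|A\setminus\{j\}|-1)(|A'\setminus\{i\}|-1)}.
\]
As $\sum_{c,i,j}|x(c,j)y(i,c)|\le q\|x\|\|y\|$, part~(i) follows. Replacing the denominators by $|A||A'|$ and adding the terms with $i=j$ changes the sum by $O(q^{-2})\|x\|\|y\|$. Hence
\begin{equation}\label{eq:bar}
\Bf_{uv}(x,y)=\bar x\cdot\bar y+O(q^{-2})\|x\|\|y\|,
\end{equation}
where $\bar x(c)=\frac1{|A'|}\sum_jx(c,j)$ and $\bar y(c)=\frac1{|A|}\sum_iy(i,c)$.

The function $z=z_{uv}$ is the part of $f$ orthogonal to all functions of $i$ and all functions of $j$. So $f=z+s(i)+t(j)+\text{const}$, where $s,t\in\mathbb R^q$ are supported on $A$ and $A'$ respectively, and each has sum zero. Then
\[
g_u=z+s(i)+\frac{s(j)}{|A|-1},\qquad g_v=z+t(j)+\frac{t(i)}{|A'|-1}.
\]
In particular, the Euclidean norms satisfy $|s|=O(q^{-1/2})\|g_u\|$ and $|t|=O(q^{-1/2})\|g_v\|$.

Expand $\langle g_u,g_v\rangle-\|z\|^2$ into four products. The product of $s(i)$ and $t(j)$ gives $-s\cdot t$. The two products with one denominator each give $s\cdot t$. The last product is $O(1/q)|s||t|$. So
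\[
\langle g_u,g_v\rangle=\|z\|^2+s\cdot t+O(q^{-2})\|g_u\|\|g_v\|.
\]
The row and column sums of $z$ vanish, so $|\bar g_u-s|=O(1/q)|s|$ and $|\bar g_v-t|=O(1/q)|t|$. With~\eqref{eq:bar} this proves~(ii).

Finally, $Q_ug_v=z+Q_u\big(t(i)/(|A'|-1)\big)$. The second term is orthogonal to $z$ and has squared norm at most $|t|^2/(|A'|-1)$. This proves~(iii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:upper}]
Write $u\sim v$ for adjacent pairs, and $u\not\sim v$ for distinct non-adjacent pairs. Degrees are at most $q$, so $\sum_{u\sim v}x_uy_v\le q|x||y|$ for all vectors $x,y$. Expanding $\|\sum_vg_v\|^2$ with Lemma~\ref{lem:edge}(ii) gives
\begin{equation}\label{eq:boch}
\gamma=1+Z+\sum_{u\sim v}\Bf_{uv}(g_u,g_v)+O(1/q).
\end{equation}
By Lemma~\ref{lem:edge}(i) the sum is $O(1)$, and so $Z=O(1)$. By Lemma~\ref{lem:edge}(iii),
\[
\sum_v\En(g_v)\le1+Z+O(1/q)=O(1).
\]

Next we bound the discarded mass $\xi=\sum_v\|(1-\omega_v)g_v\|^2$. Apply~\eqref{eq:DV} with $\nu\propto g_v^2\mu$ and $\phi=c_0q(1-\omega_v)$, where the constant $c_0>0$ is small enough that $\mu(\e^\phi)\le2$. Together with~\eqref{eq:LSI}, this gives
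\[
c_0q\,\|(1-\omega_v)g_v\|^2\le\Ent_\mu(g_v^2)+\|g_v\|^2\le O(\log q)\,\En(g_v)+\|g_v\|^2.
\]
Summing over $v$, we obtain $\xi=O((\log q)/q)$.

Now expand $\sum_c\|\Phi_c\|^2$ over pairs $(u,v)$. The diagonal terms sum to at most $1+O(1/q)$. If $u\not\sim v$, then $\omega_uQ_{u,c}$ and $\omega_vQ_{v,c}$ are commuting projections, so the pair contributes
\[
\sum_c\|\omega_u\omega_vQ_{u,c}Q_{v,c}f\|^2\le\sum_{c,c'}\|Q_{u,c}Q_{v,c'}f\|^2\le(1+O(1/q))\|z_{uv}\|^2.
\]
If $u\sim v$, the pair contributes $\Bf_{uv}(\omega_ug_u,\omega_vg_v)$, because $\omega_v$ does not depend on $\sigma_v$. By Lemma~\ref{lem:edge}(i), removing the factors $\omega$ changes the sum of these contributions by $O(\sqrt\xi)$. Comparing with~\eqref{eq:boch} gives $\sum_c\|\Phi_c\|^2\le\gamma+O(1/q+\sqrt\xi)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
Fix $c$ and consider the hidden model $(\eta,I)$. Let
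\[
U=\{v: c\in L_v,\ a_v(\eta)\ge a_v^*\},\qquad\mathcal F=(\eta,\ I\setminus U).
\]
Given $\mathcal F$, the set $I\cap U$ is hard-core with activities at most $\lambda^*$. The same holds for $(I\cap U)\setminus\{v\}$ if we also condition on $v\in I$. By Lemma~\ref{lem:hidden}, Theorem~\ref{thm:HC} applies to all these conditional laws.

If $c\in A_v(\sigma)$, then $\omega_v(\sigma)=\mathbf 1\{v\in U\}$ and $\kappa_v=1/(a_v(\sigma)-1)$. So by~\eqref{eq:proj},
\[
\Phi_c=\sum_{v\in I\cap U}g_v(\sigma)\ -\sum_{v\in U\setminus I:\ c\in A_v(\sigma)}\kappa_v\,g_v(\sigma^{v\to c}).
\]
Adding $v$ to $I$ multiplies the probability of $(\eta,I)$ by $\kappa_v$. Hence, for every function $\Psi(\eta,I)$,
\begin{equation}\label{eq:parts}
\E[\Phi_c\Psi]=\E\sum_{v\in I\cap U}g_v(\sigma)\,\nabla_v\Psi,
\end{equation}
where $\nabla_v$ acts on $I$ with $\eta$ fixed. In particular $\E[\Phi_c\mid\mathcal F]=0$.

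We choose $\Psi$ so that its gradient is close to $(g_v)$. For $v\in I\cap U$ put
\[
N_v=g_v(\sigma^{v\to\eta_v}),\qquad\bar N_v=\E[N_v\mid\mathcal F,\ v\in I],\qquad R_v=N_v-\bar N_v.
\]
Let $\Psi_c=f(\sigma)+\sum_{v\in I\cap U}\bar N_v$. Since $f(\sigma)-f(\sigma^{v\to\eta_v})=g_v(\sigma)-N_v$, we have
\[
\nabla_v\Psi_c=g_v(\sigma)-R_v\qquad(v\in I\cap U).
\]
Note that $\sum_c\E\sum_{v\in I\cap U}g_v(\sigma)^2=1-\xi$. Define $\rho\ge0$ by $\rho^2=\sum_c\E\sum_{v\in I\cap U}R_v^2$.

To bound $\rho$, apply Theorem~\ref{thm:HC} to $N_v$, given $\mathcal F$ and $v\in I$:
\[
\rho^2\le K_1\sum_{u\not\sim v}\sum_c\E\big[\mathbf 1\{u,v\in I\}(\nabla_uN_v)^2\big].
\]
Fix $u\not\sim v$ and the colors $\sigma_w$ for $w\notin\{u,v\}$, and regard $z=z_{uv}$ as a function on $A_u\times A_v$. For $c\in A_u\cap A_v$, the event $u,v\in I$ has probability $1/(a_ua_v)$. Given this event, $\eta_u$ and $\eta_v$ are independent and uniform on $A_u\setminus\{c\}$ and $A_v\setminus\{c\}$. Since $g_v-z$ does not depend on $\sigma_u$, we have $\nabla_uN_v=z(c,\eta_v)-z(\eta_u,\eta_v)$. The sum over $c$ is therefore at most
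\[
\frac2{a_ua_v}\sum_{c\in A_u\cap A_v}\left(\frac{\sum_jz(c,j)^2}{a_v-1}+\frac{\sum_{i,j}z(i,j)^2}{(a_u-1)(a_v-1)}\right)=O(1/q)\,\frac{\sum_{i,j}z(i,j)^2}{a_ua_v}.
\]
Averaging over the other colors and summing over pairs gives $\rho^2=O(Z/q)=O(1/q)$.

Finally, combine~\eqref{eq:parts}, Cauchy--Schwarz, and Theorem~\ref{thm:HC} applied to $\Psi_c$ given $\mathcal F$:
\[
1-\xi-\rho\le\sum_c\E\big[\Phi_c\,(\Psi_c-\E[\Psi_c\mid\mathcal F])\big]\le\Big(\sum_c\|\Phi_c\|^2\Big)^{1/2}\sqrt{K_1}\,(1+\rho).
\]
Since $\xi$ and $\rho$ are $o(1)$, the lemma follows. This completes the proof of Theorem~\ref{thm:improve}.
\end{proof}

\end{document}
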